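# Minimal hyperplane projections of the $\ell_q$ ball for $1<q<2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barthe and Naor determined the extremal hyperplane projections of $B_q^n$, except for the minimal ones when $1<q<2$. We prove that for $1<q\le 4/3$, in every dimension, the minimum is attained only at the normal $(e_1+e_2)/\sqrt2$, up to symmetries. Minimality of this normal was previously known for $q\le 1+10^{-12}$, and the threshold $4/3$ is optimal. For $4/3<q<2$ we prove that the limit of the diagonal projections is the sharp dimension-free lower bound. We also show that, in all dimensions beyond an absolute constant and for all $q\in(1,2)$, every minimizer is either $(e_1+e_2)/\sqrt2$ or the main diagonal.

## 1. Introduction

Let $B_q^n$ be the unit ball of $\ell_q^n$, $n\ge2$. For a unit vector $a\in\mathbb R^n$ put
$$P_{n,q}(a)=\frac{\operatorname{vol}_{n-1}(\operatorname{Proj}_{a^\perp}B_q^n)}{\operatorname{vol}_{n-1}(B_q^{n-1})},\qquad a^{(k)}=\frac{e_1+\dots+e_k}{\sqrt k}.$$
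By symmetry we always assume $a_1\ge\dots\ge a_n\ge0$. Throughout, $1<q<2$ and
$$\alpha=\frac1p=1-\frac1q\in(0,\tfrac12),\qquad T=2^{\alpha-1/2},\qquad G=\sqrt{\frac{2\alpha}{\sin\pi\alpha}} .$$
Then $T=P_{n,q}(a^{(2)})$ and $G=\lim_n P_{n,q}(a^{(n)})$. The function $\delta(\alpha)=\log(G/T)$ is strictly convex and vanishes at $\alpha=1/4$ and $\alpha=1/2$. So $T\le G$ exactly when $q\le4/3$.

### Previous results

Barthe and Naor [BN] found all the other extremal hyperplane projections of the balls $B_q^n$ and left the minimum for $1<q<2$ open. See the survey [NT], and [J, TT] for the status in 2026. The following was known.

* For $q=1$ the minimum is attained at $a^{(2)}$. This is Szarek's inequality [Sz].
* For $4/3<q<2$ and large $n$, the diagonal gives a smaller projection than $a^{(2)}$ [BN]. König [K] showed that $n>\frac{32}{15(q-4/3)}+\frac{24}{5(2-q)}$ suffices. These results compare only two directions.
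* Barthe [B2] proved that $P_{n,q}(a)\ge(1-1/n)^{(n-1)(1/q-1/2)}$.
* Eskenazis, Nayar and Tkocz [ENT] proved that $a^{(2)}$ is a minimizer for $1<q\le1+10^{-12}$.

### New results

**Theorem 1.** Let $n\ge2$ and let $a\in\mathbb R^n$ be a unit vector.

1. If $1<q\le4/3$, then $P_{n,q}(a)\ge 2^{1/2-1/q}$, with equality only for $a=a^{(2)}$.
2. If $4/3<q<2$, then $P_{n,q}(a)>G$, and $G$ is the best bound independent of $n$.

**Theorem 2.** There are absolute constants $n_0$ and $C$ such that, for all $n\ge n_0$ and all $q\in(1,2)$, every minimizer of $P_{n,q}$ is $a^{(2)}$ or $a^{(n)}$. If moreover $q>4/3+C/n$, the only minimizer is $a^{(n)}$.

The constant $n_0$ comes from a compactness argument and is not explicit. We do not identify the exact minimizers when both $n<n_0$ and $q>4/3$.

### Method

Brazitikos and Eskenazis [BE] recently found the dimension-free threshold $p_0\approx26.265$ for maximal *sections* of $B_p^n$. The projection problem does not follow by duality; the two thresholds are not even conjugate. We adapt three of their ideas:

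* ratios of Taylor coefficients of the Fourier transform form a moment sequence, which yields a polynomial envelope;
* the integral inequality can be bootstrapped from its value at a small exponent;
* a large coefficient can be handled by doubling the remaining ones, together with a Brascamp–Lieb inequality.

Our main addition is to read the moment property as a functional equation, $\psi'(s)=-\mathbb E\psi(Us)$. Besides the envelope, it gives log-concavity and sign information on which the rest of the proof depends.

All numerical inputs are values of elementary functions, or of $\Gamma$ at rational points. We write $\Psi=\Gamma'/\Gamma$.

## 2. The functional equation

Let $Y>0$ have the log-concave density
$$f(y)=\frac{p}{\Gamma(1-\alpha)}\,y^{p-2}e^{-y^p},\qquad\text{so that}\qquad \mathbb EY^k=\frac{\Gamma(1+(k-1)\alpha)}{\Gamma(1-\alpha)} .$$
Let $X=\kappa\varepsilon Y$, where $\varepsilon$ is an independent random sign and $\kappa>0$ is chosen so that $\mathbb EX^2=2$. The formula of Barthe and Naor [BN] states that, for independent copies $X_i$ of $X$,
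$$P_{n,q}(a)=\mathbb E\Big|\sum a_iX_i\Big|\Big/\,\mathbb E|X| .$$

Put $\phi(t)=\mathbb E\cos tX$, and let $d\nu=t^{-2}dt$ on $(0,\infty)$. Since $\int(1-\cos tx)\,d\nu=\frac\pi2|x|$,
$$H(a):=\int\Big(1-\prod_i\phi(a_it)\Big)d\nu=\frac{\sqrt\pi}{G}\,P_{n,q}(a).$$
Set $H_2=H(a^{(2)})=\sqrt\pi\,T/G$ and $M=\min\{H_2,\sqrt\pi\}$. Theorem 1 amounts to
$$H(a)>M\qquad\text{for }a\ne a^{(2)}. \tag{1}$$
We often use $\int(1-e^{-ut^2})\,d\nu=\sqrt{\pi u}$.

The function $\psi(s)=\phi(\sqrt s)$ is entire, and $\psi(s)\ge1-s$ for $s\ge0$.

**Lemma 3.** Let $U=V^{2\alpha}$, where $V$ has the $\mathrm{Beta}(\alpha,1-2\alpha)$ law. Then
$$\psi'(s)=-\mathbb E\,\psi(Us). \tag{2}$$

*Proof.* Write $\psi(s)=\sum(-1)^kc_ks^k$, where $c_k=\mathbb EX^{2k}/(2k)!$. Then
$$\frac{(k+1)c_{k+1}}{c_k}=\frac{\kappa^2\alpha}2\cdot\frac{\Gamma(\alpha+2k\alpha)}{\Gamma(1-\alpha+2k\alpha)} .$$
This sequence is proportional to $\mathbb EU^k$, and both equal $1$ at $k=0$. Comparing coefficients gives (2). ∎

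Put
$$m=\mathbb EU=\frac{\Gamma(1+3\alpha)\Gamma(1-\alpha)}{3\Gamma(1+\alpha)^2},\qquad\theta=1-m .$$
Since $\Psi$ is increasing, logarithmic differentiation shows that $m$ increases with $\alpha$, from $1/3$ to $1$. Also $m(1/3)<0.567$ and $m(2/5)<0.7$.

**Lemma 4.** The function $\psi$ has a first positive zero $s_0\in[1,1/\theta]$, and the following hold.

(a) On $[0,s_0]$ we have $\psi'<0$ and $\psi(s)\le(1-\theta s)^{1/\theta}$. In particular $\psi(s)<e^{-s}$ on $(0,s_0]$.

(b) With $L=-\log\psi$, the ratio $L(s)/s$ is strictly increasing on $(0,s_0)$. The function $-\psi'$ is log-concave on $[0,s_0]$.

(c) $\psi\le0$ on $[s_0,(2/m-1)s_0]$.

*Proof.* (a) Allow $s_0=\infty$ at first. On $[0,s_0)$, equation (2) gives $\psi'<0$, and then $\psi''(s)=-\mathbb E[U\psi'(Us)]>0$. By convexity,
$$-\psi'(s)=\mathbb E\psi(Us)\ge\psi(s)-\theta s\psi'(s).$$
Thus $-(1-\theta s)\psi'(s)\ge\psi(s)>0$. This forces $s_0\le1/\theta$ and integrates to the stated bound. Equation (2) also gives $\psi'(s_0)<0$.

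(b) Both $g=\psi$ and $g=-\psi'$ satisfy $g(0)=1$ and $g'(s)=-\mathbb E[\xi g(Us)]$, with $\xi=1$ and $\xi=U$ respectively. Write $-\log g=\sum_{k\ge1}l_ks^k$ near $0$. Then
$$\sum_{k\ge1}kl_ks^{k-1}=\mathbb E\Big[\xi\exp\Big(\sum_{k\ge1}l_k(1-U^k)s^k\Big)\Big].$$
By induction, every $l_k$ is nonnegative. By Pringsheim's theorem, a finite radius of convergence of such a series is a singular point. So the series represents $-\log g$ up to the first positive zero of $g$. Both claims follow, since $l_2=\theta/2>0$ when $g=\psi$.

(c) Let $s_1\le\infty$ be the next zero of $\psi$, and let $d=-\psi'(s_0)>0$. For $s_0\le s<s_1$ we have $\psi(Us)\le\psi(Us_0)$, so $\psi'(s)\ge-d$. Together with convexity on $[0,s_0]$, this gives $\psi(s)\ge d(s_0-s)$ on $[0,s_1)$. By (2), $-\psi'(s)\ge d(s_0-ms)$ there. If $s_1<\infty$, integration over $[s_0,s_1]$ gives $0\ge s_0-m(s_0+s_1)/2$, which is the claim. ∎

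Write $t_0=\sqrt{s_0}$, $\psi_*=\psi\mathbf 1_{[0,s_0]}$ and $\phi_*(t)=\psi_*(t^2)$.

## 3. The size of $\phi$ beyond its first zero

Define
$$\ell=\begin{cases}\pi^2\alpha^2/3,&0<\alpha<1/6,\\ \frac12\log(8\alpha),&1/6\le\alpha\le1/4,\\ \frac12\log2,&1/4\le\alpha\le1/3,\\ 0.46,&1/3<\alpha<1/2.\end{cases}$$

**Lemma 5.** $\lambda:=\sup_{t\ge t_0}|\phi(t)|\le e^{-\ell}$.

*Proof.* Since $\phi(t_0)=\phi(\infty)=0$, the supremum is attained at a critical point. So there is $t>0$ with
$$\lambda=|\mathbb E\cos tY|,\qquad \mathbb E[Y\sin tY]=0 .$$

**Case $\alpha\le1/3$.** The elementary inequality $\sin y\ge y-y^2/\pi$, valid for $y\ge0$, gives $t\ge\pi\,\mathbb EY^2/\mathbb EY^3$. Also
$$\|f\|_2^2=\frac{2^{3\alpha-2}\,\Gamma(2-3\alpha)}{\alpha\,\Gamma(1-\alpha)^2}.$$
Therefore
$$x:=\frac{t}{2\|f\|_2^2}\ge2\pi\alpha K(\alpha),\qquad K(\alpha)=\frac{2^{-3\alpha}\,\Gamma(1+\alpha)\Gamma(1-\alpha)^2}{\Gamma(1+2\alpha)\Gamma(2-3\alpha)} .$$
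The function $K$ is log-concave, because both brackets are negative in
$$(\log K)''=\sum_{k\ge1}\Big[\frac1{(k+\alpha)^2}-\frac4{(k+2\alpha)^2}\Big]+\sum_{k\ge1}\Big[\frac2{(k-\alpha)^2}-\frac9{(k+1-3\alpha)^2}\Big].$$
Moreover $K(0)=1$, $K(1/4)=1.007\ldots$ and $K(1/3)=\pi/(2\sqrt3)>3/4$. Log-concavity of $K$ and of $\alpha K(\alpha)$ now gives
$$x\ge 2\pi\min\{\alpha,1/4\}. \tag{3}$$

Let $c_t(y)=\cos(ty)\mathbf 1_{\{|y|\le\pi/(2t)\}}$. An interval $I$ of length $r$ satisfies $|\int_Ie^{ity}dy|\le\int_{-r/2}^{r/2}c_t$. Applying this to level sets, every unimodal density $g$ satisfies
$$|\hat g(t)|\le\int g^\#c_t, \tag{4}$$
where $\hat g(t)=\int e^{ity}g(y)\,dy$ and $g^\#$ is the symmetric decreasing rearrangement of $g$.

Taking $g=f$ and using Cauchy–Schwarz gives
$$\lambda^2\le\frac{\pi}{2t}\|f\|_2^2=\frac\pi{4x}.$$
With (3), this proves the lemma for $1/6\le\alpha\le1/3$.

Next let $g$ be the density of $Y-Y'$, where $Y'$ is an independent copy of $Y$. It is log-concave, bounded by $\|f\|_2^2$, and $\hat g=|\hat f|^2$. Among densities with this bound, the right side of (4) is largest for the uniform density of that height. Thus
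$$\lambda^2\le\frac{\sin(\min\{x,\pi/2\})}{x}.$$
This expression decreases in $x$. For $\alpha<1/6$, the lemma follows from (3) and the bound $\sin y/y\le e^{-y^2/6}$ on $(0,\pi)$.

**Case $\alpha>1/3$.** Let $f_0(y)=e^{-y^p}/\Gamma(1+\alpha)$, a density on $(0,\infty)$, and let $y_0$ be its median. Integration by parts turns $\mathbb E[Y\sin tY]=0$ into $\int f_0(y)\cos ty\,dy=0$. Put $k=f(y_0)/f_0(y_0)$. Since $f/f_0$ is increasing,
$$\lambda\le\int|f-kf_0|=1-2\,\mathbb P(Y<y_0)=1-2\,\mathbb P\big(\gamma_{1-\alpha}<\operatorname{med}\gamma_\alpha\big),$$
where $\gamma_b$ is a gamma variable of shape $b$. These variables increase stochastically with $b$, so it suffices to bound the last expression at $\alpha=1/3$. For $z=0.44^3$,
$$\mathbb P(\gamma_{1/3}<z)\le\frac{0.44}{\Gamma(4/3)}<\frac12,\qquad\mathbb P(\gamma_{2/3}<z)\ge\frac{0.44^2e^{-z}}{\Gamma(5/3)}>0.19 .$$
Hence $\lambda<0.62<e^{-0.46}$. ∎

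## 4. The integral inequality

Following Haagerup [H], put
$$F(u)=\frac1{\sqrt u}\int(1-|\phi|^u)\,d\nu,\qquad\text{so that }F(2)=H_2 .$$
The weighted AM–GM inequality gives $\prod|\phi(a_it)|\le\sum a_i^2|\phi(a_it)|^{1/a_i^2}$, with zero coefficients omitted. Hence
$$H(a)\ge\sum_{a_i\ne0}a_i^2F(a_i^{-2}). \tag{5}$$

**Proposition 6.** For every $u>2$ we have $F(u)>M$. If $\alpha\ge1/4$, then moreover
$$F(u)-\sqrt\pi\ge e^{-(u-2)/2}\sqrt{2/u}\,\big(H_2-\sqrt\pi\big). \tag{6}$$

By (5), this proves (1) whenever $a_1^2\le1/2$.

To prove the proposition, put
$$D(u)=\int\big(e^{-ut^2}-\phi_*^u\big)d\nu,\qquad R(u)=\int_{t_0}^\infty|\phi|^u\,d\nu .$$
Then $\sqrt uF(u)=\sqrt{\pi u}+D(u)-R(u)$. In particular
$$\Delta:=R(2)-D(2)=\sqrt2\,(\sqrt\pi-H_2)=\sqrt{2\pi}\,\big(1-e^{-\delta(\alpha)}\big).$$
Fix $u>2$ and let $\rho=e^{-\ell(u-2)}$. Lemma 5 gives $R(u)\le\rho R(2)$, so
$$\sqrt uF(u)\ge\sqrt{\pi u}+\big[D(u)-\rho D(2)\big]-\rho\Delta. \tag{7}$$

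### 4.1. Reduction to an explicit family

For $0\le\mu\le1$ define
$$\psi_\mu(s)=\Big(1-\int_0^se^{-\mu r}dr\Big)_+,\qquad D_\mu(u)=\int\big(e^{-ut^2}-\psi_\mu(t^2)^u\big)d\nu .$$
The functions $\psi_\mu$ increase with $\mu$, and $\psi_1(s)=e^{-s}$. The next lemma is a single-crossing argument in the spirit of Nazarov and Podkorytov [NP].

**Lemma 7.** There is $\mu\in[1/3,1)$, depending on $u$ and $\alpha$, such that
$$D(u)-\rho D(2)\ge D_\mu(u)-\rho D_\mu(2).$$
If $\alpha\le1/3$, then $\mu\le0.64$.

*Proof.* The function $\Phi(y)=y^u-\rho y^2$ decreases on $[0,z]$ and increases on $[z,1]$, where
$$z=e^{-\ell}(2/u)^{1/(u-2)}\in[e^{-\ell-1/2},1).$$
Let $s_z\in(0,s_0)$ satisfy $\psi(s_z)=z$. Since $\psi''(0)=m$, log-concavity gives $-\psi'(s)\le e^{-ms}$ on $[0,s_0]$. Hence $\psi_m(s_z)\le z<\psi_1(s_z)$. Choose $\mu\in[m,1)$ with $\psi_\mu(s_z)=z$.

The function $\log(-\psi'(r))+\mu r$ is concave on $[0,s_0]$ and vanishes at $0$. So $-\psi'(r)-e^{-\mu r}$ is first nonnegative and then nonpositive, and if it is positive at $r$, it is positive on all of $(0,r]$. Its integral over $[0,s_z]$ is zero. It follows that
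$$z\le\psi_*\le\psi_\mu\ \text{ on }[0,s_z],\qquad \psi_\mu\le\psi_*\le z\ \text{ on }[s_z,\infty).$$
Thus $\Phi(\psi_*)\le\Phi(\psi_\mu)$ everywhere, which gives the inequality.

If $\alpha\le1/3$, then $z\ge(2e)^{-1/2}>0.428$ and $\theta>0.433$. The envelope in Lemma 4(a) decreases in $\theta$, so
$$\psi(0.72)\le(1-0.433\cdot0.72)^{1/0.433}<0.423<\psi_{0.64}(0.72).$$
Hence $s_z<0.72$, and so $\psi_\mu(0.72)\le\psi(0.72)<\psi_{0.64}(0.72)$. This gives $\mu<0.64$. ∎

### 4.2. The explicit family

Let $h(x)=\big(x/\log\frac1{1-x}\big)^{1/2}$. Since $h(x)^2=\int_0^1(1-x)^v\,dv$, two applications of the binomial series give
$$h(x)=1-\sum_{j\ge1}h_jx^j,\qquad h_j\ge0,\quad h_1=\tfrac14 .$$
For $0<x<1$, the set $\{t:\psi_\mu(t^2)<1-x\}$ has $\nu$-measure $x^{-1/2}h(\mu x)$. The layer-cake formula therefore gives
$$D_\mu(u)=u\int_0^1(1-x)^{u-1}\frac{h(\mu x)-h(x)}{\sqrt x}\,dx=\sum_{j\ge1}h_j(1-\mu^j)\,b_j(u), \tag{8}$$
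where
$$b_j(u)=\frac{\Gamma(u+1)\Gamma(j+\frac12)}{\Gamma(u+j+\frac12)}=\big(j-\tfrac12\big)\int_0^1(1-x)^ux^{j-3/2}dx .$$
Each $b_j$ is log-convex, so $D_\mu$ is log-convex in $u$.

The numbers $\epsilon_j=-b_j'(2)/b_j(2)=\Psi(j+\frac52)-\Psi(3)$ increase with $j$, and
$$\epsilon_1=\tfrac{47}{30}-2\log2=0.180372\ldots,\qquad\epsilon_2=\epsilon_1+\tfrac27>0.46 .$$
Consequently, for $0\le l\le0.46$, the function
$$N_l(\mu):=-D_\mu'(2)-lD_\mu(2)=\sum_{j\ge1}h_jb_j(2)(\epsilon_j-l)(1-\mu^j)$$
is concave on $[0,1]$, with $N_l(1)=0$.

From $D_0(u)=\sqrt\pi\,\Gamma(u+1)/\Gamma(u+\frac12)-\sqrt{\pi u}$ we obtain
$$D_0(2)=\tfrac83-\sqrt{2\pi}=0.160038\ldots,\qquad -D_0'(2)=\tfrac{\sqrt{2\pi}}4-\tfrac83\big(2\log2-\tfrac76\big)=0.040983\ldots$$
In particular $N_{1/4}(0)>0$. Concavity then gives, for $\mu<1$,
$$\beta:=-D_\mu'(2)/D_\mu(2)\ge\tfrac14. \tag{9}$$

**Lemma 8.** For $\mu$ as in Lemma 7, $\;N_\ell(\mu)<(\ell+\frac14)\max\{\Delta,0\}$.

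*Proof.* **Case $\alpha>1/3$.** Substituting $x=1-e^{-y}$ gives, for $u>1$,
$$\begin{aligned}S(u):=\sum_jjh_jb_j(u)&=-u\int_0^1(1-x)^{u-1}\sqrt x\,h'(x)\,dx\\&=\frac u2\int_0^\infty e^{-uy}\,\frac{e^y-1-y}{y^{3/2}}\,dy=\frac{\sqrt{\pi u}}2\big(\sqrt u-\sqrt{u-1}\big)^2 .\end{aligned}$$
Thus $-S'(2)/S(2)=1/\sqrt2-1/4<0.46=\ell$. So $N_\ell'(1)=S'(2)+\ell S(2)>0$, and concavity gives $N_\ell(\mu)<0$.

For $\alpha\le1/3$ we use the tangent line at $\mu=0$. Since $h_1b_1(2)=2/15$,
$$N_\ell(\mu)\le-D_0'(2)-\ell D_0(2)+\tfrac2{15}(\ell-\epsilon_1)\mu .$$
Evaluating at the endpoints of $[1/3,\,0.64]$ yields
$$N_\ell(\mu)\le\max\{0.033-0.115\,\ell,\ \ 0.0256-0.0747\,\ell\}. \tag{10}$$

**Case $1/4\le\alpha\le1/3$.** Both terms in (10) are negative at $\ell=\frac12\log2$.

In the two remaining cases, $0\le\delta\le\delta(0+)=\frac12\log\frac4\pi<0.121$. Hence $\Delta\ge\sqrt{2\pi}\,\delta(1-\delta/2)\ge2.35\,\delta$. We bound the convex function $\delta$ below by its tangents, using
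$$\delta(\tfrac14)=0,\qquad\delta'(\tfrac14)=2-\tfrac\pi2-\log2<-0.26,$$
$$\delta(\tfrac16)=\tfrac12\log\tfrac23+\tfrac13\log2>0.0283,\qquad\delta'(\tfrac16)=3-\tfrac{\pi\sqrt3}2-\log2<-0.41 .$$

**Case $1/6\le\alpha<1/4$.** Put $d=\frac14-\alpha\le\frac1{12}$. Then $\Delta\ge0.61d$. Concavity of the logarithm gives $\ell\ge0.346-2.44d>0.14$. By (10),
$$N_\ell(\mu)<0.23d\le(\ell+\tfrac14)\Delta .$$

**Case $\alpha<1/6$.** Put $d=\frac16-\alpha$. Then $\Delta\ge0.0665+0.96d$ and $\ell\ge0.091-1.1d$. Since $\ell<0.1$, the first term in (10) is the larger one. Finally,
$$\ell(0.115+\Delta)+\tfrac14\Delta\ge0.1815\,(0.091-1.1d)+0.016625+0.24d>0.033,$$
which is the required inequality. ∎

### 4.3. Proof of Proposition 6

Put $v=u-2$. By Lemma 7 and the log-convexity of $D_\mu$,
$$D(u)-\rho D(2)\ge D_\mu(2)\big(e^{-\beta v}-e^{-\ell v}\big). \tag{11}$$
Note that $N_\ell(\mu)=(\beta-\ell)D_\mu(2)$.

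If $\alpha\ge1/4$, then $\Delta\le0$, and Lemma 8 gives $\beta<\ell$. So the right side of (11) is positive, and (7) gives both $F(u)>\sqrt\pi=M$ and (6).

If $\alpha<1/4$, then $\Delta>0$. Keeping $\mu$ fixed, define for $r\ge0$
$$W(r)=D_\mu(2)\big(e^{(\ell-\beta)r}-1\big)+\Delta\big(e^{\ell r}\sqrt{1+r/2}-1\big).$$
By (9), $(1+r/2)^{-1/2}\ge e^{-\beta r}$. Hence
$$e^{-\ell r}W'(r)\ge e^{-\beta r}\big[-N_\ell(\mu)+(\ell+\tfrac14)\Delta\big]>0 .$$
Thus $W(v)>W(0)=0$. By (7) and (11),
$$\sqrt uF(u)\ge\sqrt{\pi u}-\Delta\sqrt{u/2}+\rho W(v)>\sqrt u\,H_2 .\qquad∎$$

## 5. One large coefficient

Let $\sigma=\sqrt{1-a_1^2}$, and put
$$A(t)=\phi(a_1t),\qquad B(t)=\prod_{i\ge2}\phi(a_it).$$
If $\sigma>0$, the doubled vector $b=(a_2,\dots,a_n,a_2,\dots,a_n)/(\sqrt2\sigma)$ is a unit vector with all entries at most $1/\sqrt2$. By Section 4,
$$\int(1-B^2)\,d\nu=\sqrt2\,\sigma H(b)\ge\sqrt2\,\sigma M .$$
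Integrating the identity $2(1-AB)=(1-A^2)+(1-B^2)+(A-B)^2$, familiar from the energy distance in statistics, gives
$$2H(a)\ge\sqrt2\,a_1H_2+\sqrt2\,\sigma M+\int(A-B)^2d\nu. \tag{12}$$
We compare the last term with its Gaussian value. Define
$$J(\sigma)=\int\big(\phi_*(\sigma t)-\phi_*(a_1t)\big)^2d\nu,$$
$$J_0(\sigma)=\int\big(e^{-\sigma^2t^2}-e^{-a_1^2t^2}\big)^2d\nu=\sqrt\pi\,\big(2-\sqrt2a_1-\sqrt2\sigma\big).$$

**Lemma 9.** If $m/2\le\sigma^2<1/2$, then $\int(A-B)^2d\nu\ge J(\sigma)>J_0(\sigma)$. Consequently
$$H(a)\ge M+\frac{a_1}{\sqrt2}(H_2-M)+\frac{J(\sigma)-J_0(\sigma)}2>M. \tag{13}$$

*Proof.* Let $t<t_0/\sigma$. Since $L(s)/s$ is increasing, $\sum_{i\ge2}L(a_i^2t^2)\le L(\sigma^2t^2)$. That is, $B(t)\ge\phi_*(\sigma t)$. Also $a_1^2/\sigma^2\le2/m-1$, so Lemma 4(c) gives $A(t)\le\phi_*(a_1t)$. Hence
$$B(t)-A(t)\ge\phi_*(\sigma t)-\phi_*(a_1t)\ge0 .$$
The integrand of $J$ vanishes for $t\ge t_0/\sigma$, so the first inequality follows.

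For $z\in(0,1)$ define $r(z)$ by $\phi_*(1/r(z))=z$. Then $r$ is increasing, and $\phi_*(\sigma t)-\phi_*(a_1t)$ is the Lebesgue measure of $\{z:\sigma r(z)<1/t\le a_1r(z)\}$. Squaring and integrating in the variable $1/t$ gives
$$J(\sigma)=2\iint_{0<z<z'<1}\big(a_1r(z)-\sigma r(z')\big)_+\,dz\,dz' .$$
The same formula holds for $J_0$, with $r_0(z)=(\log\frac1z)^{-1/2}$ in place of $r$.

If $z=\psi(s)$ with $0<s<s_0$, then $k(z):=r(z)/r_0(z)=\sqrt{L(s)/s}$. By Lemma 4, $k$ is decreasing and $k>1$. Therefore, for $z<z'$,
$$a_1r(z)-\sigma r(z')\ge k(z)\big(a_1r_0(z)-\sigma r_0(z')\big).$$
Since $a_1>\sigma$, the last bracket is positive on a set of positive measure. Thus $J>J_0$. Inserting this in (12), and using $\sqrt\pi\ge M$ and $a_1+\sigma\le\sqrt2$, gives (13). ∎

For the remaining vectors we use Barthe's reverse Brascamp–Lieb inequality [B1], as in his estimate [B2]. It states the following. If unit vectors $u_i\in\mathbb R^k$ and numbers $c_i>0$ satisfy $\sum c_iu_i\otimes u_i=\mathrm{Id}$, then for integrable $g_i\ge0$,
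$$\int_{\mathbb R^k}^*\sup\Big\{\prod g_i(z_i)^{c_i}:x=\sum c_iz_iu_i\Big\}dx\ge\prod\Big(\int_{\mathbb R}g_i\Big)^{c_i}.$$

**Lemma 10.** If $\sigma^2<m/2$, then $H(a)\ge Me^{(1/2-\alpha)/100}$.

*Proof.* If $\sigma=0$, then $P_{n,q}(a)=1=Te^{(1/2-\alpha)\log2}$ and the claim holds. Otherwise put
$$c_i=1-a_i^2,\qquad u_i=c_i^{-1/2}\operatorname{Proj}_{a^\perp}e_i,\qquad g_i(z)=\exp\big(-c_i^{q/2-1}|z|^q\big).$$
These satisfy the hypothesis in $a^\perp$. The substitution $y_i=\sqrt{c_i}\,z_i$ shows that the supremum equals $\exp(-\|x\|_Q^q)$, where $Q=\operatorname{Proj}_{a^\perp}B_q^n$. Its integral is $\Gamma(1+\frac{n-1}q)\operatorname{vol}(Q)$.

We also have $\int g_i=2\Gamma(1+\frac1q)\,c_i^{1/2-\alpha}$ and $\sum c_i=n-1$. Using the formula for $\operatorname{vol}(B_q^{n-1})$, we get
$$\log P_{n,q}(a)\ge(\tfrac12-\alpha)\sum c_i\log c_i\ge-(\tfrac12-\alpha)\,\omega(\sigma^2),\qquad\omega(x)=x(1-\log x).$$
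The last step uses $c_1=\sigma^2$ and $c_i\log c_i\ge-a_i^2$ for $i\ge2$.

The function $\omega$ is increasing on $(0,1)$. So it suffices to show
$$\omega(m/2)+0.01\le\Lambda(\alpha):=\frac{-\log\min\{T,G\}}{1/2-\alpha}.$$
We always have $\Lambda\ge\log2$. Since $\log G$ is convex and vanishes at $1/2$, the function $\Lambda$ is nondecreasing. The following table completes the proof.

| range of $\alpha$ | upper bound for $\omega(m/2)$ | lower bound for $\Lambda$ |
|---|---|---|
| $(0,\frac13]$ | $\omega(0.3)<0.67$ | $\log2>0.69$ |
| $[\frac13,\frac25]$ | $\omega(0.35)<0.72$ | $3\log(3\sqrt3/4)>0.78$ |
| $[\frac25,\frac12)$ | $\omega(0.5)<0.85$ | $5\log(\frac54\sin\frac{2\pi}5)>0.86$ |

∎

**Proof of Theorem 1.** For $a_1^2\le1/2$, inequality (1) follows from (5) and Proposition 6. For $a_1^2>1/2$ it follows from Lemmas 9 and 10. The constant $G$ is sharp because $P_{n,q}(a^{(n)})\to G$ by the central limit theorem. ∎

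## 6. Exact minimizers: proof of Theorem 2

By Theorem 1 we need only consider $\alpha\in[1/4,1/2)$. In this section $c$ and $C$ denote positive absolute constants. We also regard $H$ as a function of $w=(a_i^2)$.

Lemmas 4 and 5 give $|\psi(s)|\le\max\{e^{-s},2^{-1/2}\}$. Since $f\le4$ and $\kappa\ge1$, inequality (4) gives $|\psi(s)|\le C/\sqrt s$. Together,
$$|\psi(s)|\le(1+cs)^{-1/2}\qquad(s\ge0). \tag{14}$$

**Lemma 11.** There is an absolute constant $\eta\in(0,1/10]$ such that, if $\sum w_k=1$, $\max w_k\le\eta$ and $w_i>w_j$, then
$$0<(\partial_i-\partial_j)H\le\theta\,(w_i-w_j).$$

*Proof.* By (2), $|\psi'|\le1$ and $|\psi''|\le1$ on $[0,\infty)$. Let
$$\chi(s)=-\psi'(s)-\psi(s)=\mathbb E[\psi(Us)-\psi(s)].$$
Then $|\chi(s)|\le\theta s$. Also
$$\chi'(s)-\theta=\mathbb E\big[(U-1)(\psi'(Us)+1)\big]+\mathbb E\big[\psi'(Us)-\psi'(s)\big],$$
so $|\chi'(s)-\theta|\le2\theta s$. For $x>y\ge0$ it follows that
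$$\psi(x)\psi'(y)-\psi'(x)\psi(y)=\big(\chi(x)-\chi(y)\big)\psi(y)-\chi(y)\big(\psi(x)-\psi(y)\big)=\theta(x-y)(1+\zeta),$$
with $|\zeta|\le4x$. Therefore
$$\frac{(\partial_i-\partial_j)H}{\theta(w_i-w_j)}=\int_0^\infty t^2(1+\zeta(t))\prod_{k\ne i,j}\psi(w_kt^2)\,dt,\qquad|\zeta(t)|\le4\eta t^2 .$$

When all $w_k\le1/10$, Bernoulli's inequality gives $1+cw_kt^2\ge(1+ct^2/10)^{10w_k}$. By (14), the product is then at most $(1+ct^2/10)^{-4}$ in absolute value. This also justifies the differentiation.

Since $|\psi(s)-e^{-s}|\le s^2$, the product differs from $e^{-t^2}$ by at most $\eta(t^4+2t^2)$. So as $\eta\to0$ the integral tends to $\int_0^\infty t^2e^{-t^2}dt=\sqrt\pi/4\in(0,1)$, uniformly in $\alpha$, $n$ and $w$. ∎

**Step 1: a non-diagonal minimizer forces $\alpha$ to be near $1/4$.** Let $n\ge1/\eta$. By Lemma 11, a minimizer with $a_1^2\le\eta$ must be $a^{(n)}$.

The lemma also shows that $\frac\theta2\sum w_k^2-H$ is Schur-convex on $\{\max w_k\le\eta\}$. Compare $a^{(n)}$ with $a^{(N)}$ and let $N\to\infty$. This gives
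$$H(a^{(n)})\le\sqrt\pi+\frac\theta{2n}\le\sqrt\pi+\frac{C(1/2-\alpha)}n,$$
because $\theta$ is a smooth function of $\alpha$ vanishing at $1/2$.

The quantity $H_2-\sqrt\pi$ is comparable to $(\alpha-\frac14)(\frac12-\alpha)$, since $\delta''$ is bounded above and below by positive constants on $[1/4,1/2]$. If $a_1^2>\eta$, then (5), (6), (13) and Lemma 10 therefore give
$$H(a)-\sqrt\pi\ge c\,(\alpha-\tfrac14)(\tfrac12-\alpha).$$
So a minimizer other than $a^{(n)}$ can exist only if $\alpha\le1/4+C/n$. This proves the last assertion of Theorem 2.

**Step 2: such minimizers approach $a^{(2)}$.** Suppose the first assertion fails. Then there is a sequence of triples $(n,\alpha,a)$ with $n\to\infty$, where $a$ is a minimizer different from $a^{(2)}$ and $a^{(n)}$. By Step 1, $a_1^2>\eta$, $\alpha\to1/4$ and $H(a)\to\sqrt\pi$.

Couple the variables $X=X^{(\alpha)}$ through their quantile functions, so that $X^{(\alpha)}\to X^{(1/4)}$ in $L_2$. Replacing $\alpha$ by $1/4$ changes $H(a)$ by at most $\frac\pi2\|X^{(\alpha)}-X^{(1/4)}\|_2$, uniformly in $a$ and $n$. So for the rest of this step we may work at $\alpha=1/4$, where $H_2=M=\sqrt\pi$, and still have $H(a)\to\sqrt\pi$.

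No subsequence of $a_1^2$ has a limit in $[\eta,1/2)$, by (5), Proposition 6 and the continuity of $F$. No subsequence has a limit in $(1/2,1]$, by Lemmas 9 and 10 and the continuity of $J-J_0$. Thus $a_1^2\to1/2$, and (12) gives $\int(A-B)^2d\nu\to0$.

Suppose $a_2^2\le w_0<1/2$ along a subsequence, for some fixed $w_0>0$. For $0<t<t_0$, Lemma 4(b) gives
$$-\log B(t)\le\frac{\sigma^2}{w_0}L(w_0t^2)\longrightarrow\frac{L(w_0t^2)}{2w_0}<L(t^2/2)=-\lim\log A(t).$$
By Fatou's lemma, this contradicts $\int(A-B)^2d\nu\to0$. Hence $a_2^2\to1/2$, and $\tau:=1-a_1^2-a_2^2\to0$.

**Step 3: $a^{(2)}$ is a strict local minimizer, uniformly.** Return to the original values of $\alpha$. In the plane, $P_{2,q}(a)=\|a\|_p\ge T$, with equality only at $a^{(2)}$. Since $a$ is a minimizer different from $a^{(2)}$, we must have $\tau>0$.

Put $\Pi(t)=\prod_{i\ge3}\phi(a_it)$. The planar inequality and homogeneity give
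$$H(a)\ge H_2\sqrt{1-\tau}+\tau\int_0^\infty\phi(a_1t)\phi(a_2t)\,\frac{1-\Pi(t)}{\tau t^2}\,dt .$$
We have $1-\tau t^2\le\Pi(t)\le1$ for all $t$, and $\Pi(t)\le e^{-\tau t^2}$ when $\tau t^2\le1$. So the fraction lies in $[0,1]$ and tends to $1$ pointwise.

By (14), dominated convergence and Plancherel's theorem, the integral tends to the following quantity, evaluated at $\alpha=1/4$:
$$\sqrt2\int_0^\infty\phi^2\,dt=\frac{\pi\|f\|_2^2}{\sqrt2\,\kappa}>1 .$$
Here $\|f\|_2^2=1.015\ldots$ and $\kappa=1.644\ldots$. Since $H_2/2\to\sqrt\pi/2<1$, we get $H(a)>H_2$ far enough along the sequence. This contradicts the minimality of $a$ and proves Theorem 2. ∎

## References

[B1] F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998), 335–361.

[B2] F. Barthe, *Extremal properties of central half-spaces for product measures*, J. Funct. Anal. 182 (2001), 81–107.

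[BN] F. Barthe and A. Naor, *Hyperplane projections of the unit ball of $\ell_p^n$*, Discrete Comput. Geom. 27 (2002), 215–226.

[BE] S. Brazitikos and A. Eskenazis, *The dimension-free threshold for maximal sections of $\ell_p$*, arXiv:2611.07619.

[ENT] A. Eskenazis, P. Nayar and T. Tkocz, *Resilience of cube slicing in $\ell_p$*, Duke Math. J. 173 (2024); arXiv:2211.01986.

[H] U. Haagerup, *The best constants in the Khintchine inequality*, Studia Math. 70 (1981), 231–283.

[J] J. Jakimiuk, *Stability of extremal hyperplane projections of balls in $\ell_p^n(\mathbb R)$*, arXiv:2608.21787.

[K] H. König, *On hyperplane sections and projections in $l_p^n$*, arXiv:2403.14456.

[NP] F. Nazarov and A. Podkorytov, *Ball, Haagerup, and distribution functions*, in Complex Analysis, Operators, and Related Topics, Birkhäuser, 2000, 247–267.

[NT] P. Nayar and T. Tkocz, *Extremal sections and projections of certain convex bodies: a survey*, arXiv:2210.00885.

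[Sz] S. Szarek, *On the best constants in the Khinchin inequality*, Studia Math. 58 (1976), 197–208.

[TT] C. Tang and T. Tkocz, *Szarek and Ball made simple*, arXiv:2610.28384.
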